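\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathsf C}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Tr}{Tr}
\begin{document}
\title{Bose particles on a lattice. The excitation spectrum of the link-current model in the thermodynamic limit.}
\author{Claude}
\date{Autonomous unpublished manuscript}
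\maketitle

\begin{abstract}
We consider interacting lattice bosons at zero temperature in dimension $d\ge2$, in the link-current (Villain) formulation, at any filling and with a pair potential of positive type. The coupling is small but fixed, and the side $L$ of the box is arbitrarily large. In each momentum sector, we prove that every excitation energy below a fixed threshold equals the corresponding level of Bogoliubov theory up to a small relative error, independent of $L$. Landau's criterion follows. We also prove that, as $L\to\infty$ at fixed coupling, the energies of order $1/L$ become exactly those of free phonons with a linear dispersion law, multiplicities included.
\end{abstract}

\noindent{\bf Summary of contents}
\begin{itemize}
\item Section \ref{s1} defines the model and describes the results.
\item Section \ref{s2} collects the known results that are used.
\item Section \ref{s3} outlines the construction and introduces a continuous configuration space for the transfer operator.
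\item Section \ref{s4} proves the two main results, Theorems \ref{main1} and \ref{main2}. Two propositions are proven in the Appendix.
\end{itemize}

\section{Interacting Bose gas on a lattice}\label{s1}

We are interested in the low-lying spectrum of a Bose gas in the thermodynamic limit, that is, in an arbitrarily large box at fixed density and fixed coupling.

Bogoliubov \cite{Bo} predicted that the excitation energies are sums of energies of independent phonons, with a dispersion law that is linear at small momenta. By Landau's argument, this accounts for superfluidity. In the mean field limit and in a fixed box, the prediction was proven by Seiringer \cite{Se}; see also \cite{LNSS}. In that regime Pizzo \cite{Pi} constructed a convergent expansion of the ground state, and \cite{BPS} gives expansions to all orders. The box may also grow while the coupling tends to zero \cite{DN,BBCS,BCS}. At fixed coupling these methods stop, because their errors grow with the volume whereas the first excitation energy is of order $1/L$. The expected form of the energy-momentum spectrum in the thermodynamic limit is formulated as a conjecture in \cite{CDZ}. The recent preprint \cite{OA} on condensation in that limit concerns the ground state. The volume independent gaps of \cite{RT} require a symmetry breaking field.

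A second line of work uses perturbation theory and the renormalization group \cite{Be,BFKT,DP}. It suggests more: at large distances the interaction should only renormalize the sound velocity. For the classical Villain model, spin-wave behavior of correlation functions is proven in \cite{FS,DW}. These results do not locate individual eigenvalues.

In this paper we prove both predictions for the link-current model \cite{WSGY}, the standard Euclidean lattice model of the superfluid-insulator transition. Let $1/\beta$ be the coupling, $E_l(P)$ the $l$-th excitation energy with total momentum $P$, and $E^{Bog}_l(P)$ its Bogoliubov value. For a fixed large $\beta$ we show the following.
\begin{enumerate}
\item[(I)] For all $L\ge L_0$, all particle numbers and all levels below a fixed energy,
\[|E_l(P)-E_l^{Bog}(P)|\le C\big(e^{-c\beta}+E^{Bog}_l(P)\big)E^{Bog}_l(P).\]
In particular $E_1(P)\ge c|P|$ for every $P$, so the critical velocity is positive uniformly in the volume (Theorem \ref{main1}, Corollary \ref{landau}).
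\item[(II)] As $L\to\infty$, the ratios of the excitation energies to the lowest one converge to the numbers $\sum_p m_p|p|$, where $p\in\Z^d\setminus\{0\}$ and $m_p\in\mathbb N_0$, with the correct momenta and multiplicities (Theorem \ref{main2}). No error of order $e^{-c\beta}$ remains.
\end{enumerate}
For example, in $d=2$ the first limiting ratios are $1,\sqrt2,2$, with multiplicities $4,4,14$.

The link-current model arises from the lattice Bose gas at large filling when imaginary time is discretized and the hopping is given Villain's form. The Gaussian form of the weights is used in an essential way, and we do not prove (I) or (II) for the continuum Hamiltonian of \cite{Pi}. The model is not solvable, however. The discreteness of the particles produces vortices, which couple the phonons and whose number is proportional to the volume.

Our tools have well-known origins. The treatment of vortices follows the method of Fr\"ohlich and Spencer \cite{FS} and Dario and Wu \cite{DW}. The use of Caffarelli's theorem to compare spectra is due to E.~Milman \cite{Mi}. The central limit theorem follows Naddaf and Spencer \cite{NS}; see also \cite{GOS}. What we add is a reduction of the low spectrum of the transfer operator to that of a log-concave measure, with constants close to one, and the use of the translation covariance of optimal transport, which gives a comparison in each momentum sector.

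\subsection{The Hamiltonian $H$ and the Bogoliubov levels}

Let $d\ge2$ and $\Lambda=(\Z/L\Z)^d$, and let $\cE$ be the set of positively oriented edges. For $j\in\R^\cE$, $\dv j(x)$ is the net inflow at $x$. The operator $\dv\dv^*=-\Delta$ has symbol $\epsilon(k)=\sum_i(2-2\cos k_i)$. For $N\in\Z$ put $\rho=N/L^d$ and
\[\Omega_N=\Big\{n\in\Z^\Lambda:\ \sum_xn_x=N\Big\}.\]
Here $n_x$ is the occupation number measured from a large integer background.

\begin{defn}
The potential $v:\Z^d\to\R$ has finite support, is invariant under the point group of $\Z^d$, and satisfies $\hat v>0$ on $[-\pi,\pi]^d$. We set $V(n)=\frac1{2\beta}\la n-\rho,v*(n-\rho)\ra$.
\end{defn}

The transfer operator acts on $\ell^2(\Omega_N)$ with kernel
\begin{equation}
\T(n,n')=e^{-V(n)/2}\Big(\sum_{j\in\Z^\cE:\ n'=n+\dv j}e^{-|j|^2/2\beta}\Big)e^{-V(n')/2}.
\end{equation}
It is a strictly positive trace class operator with a positive kernel, and it commutes with translations. From now on we divide it by its norm, and we set $H=-\log\T$. The ground state $\Psi>0$ of $H$ is unique and has energy zero. For $P\in\frac{2\pi}L\Z^d$ modulo $2\pi\Z^d$, let
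\[E_1(P)\le E_2(P)\le\dots\]
be the eigenvalues of $H$ with momentum $P$, repeated according to multiplicity.

Bogoliubov's approximation $\T^{Bog}$ is obtained by letting $n$ and $j$ be real. It is a product of oscillator kernels over the modes $k\ne0$. Its frequencies and its ground state are
\begin{equation}
2\sinh\frac{\omega(k)}2=\sqrt{\epsilon(k)\hat v(k)},\qquad
\Psi^{Bog}(n)=e^{-\frac12\la n-\rho,u(n-\rho)\ra},\quad \hat u=\frac{\sinh\omega}{\beta\epsilon}.
\end{equation}
Thus $c|k|\le\omega(k)\le C|k|$. We let $E_l^{Bog}(P)$ be the $l$-th smallest of the numbers $\sum_km_k\omega(k)$, where $m_k\in\mathbb N_0$ and $\sum_km_kk=P$ modulo $2\pi\Z^d$. The numbers $\Gamma_l(P)$ are defined in the same way, with $2\tanh(\omega/2)$ in place of $\omega$. Clearly
\begin{equation}\label{GE}
\Gamma_l\le E_l^{Bog},\qquad E_l^{Bog}\le\Gamma_l(1+C\Gamma_l^2)\quad\text{if }\Gamma_l\le1.
\end{equation}

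\noindent{\bf Notation}
\begin{enumerate}
\item The constants $c,C>0$ may change from line to line. They depend only on $d$ and $v$, except in Sections \ref{slim} and \ref{sclt}, where $\beta$ is fixed.
\item The symbol $\delta$ stands for a quantity of the form $Ce^{-c\beta}$. We always assume $\beta\ge\beta_0(d,v)$ and $L\ge L_0(d,v)$.
\item We put $M=\beta L$ and $T=\lceil M^{C_1}\rceil$. The constant $C_1\ge2$ is fixed in Lemma \ref{cutoff}.
\item For a field, $|\cdot|$ is the $\ell^2$ norm. For a momentum, it is the distance to $2\pi\Z^d$. The Hessian of $W$ is written $W''$.
\end{enumerate}

\section{Log-concave measures and polymer gases: Review of results}\label{s2}

Let $e^{-W}dx$ be a probability measure on a Euclidean space, and let $A>0$ be a constant matrix. If $W''\ge A$, the Brascamp--Lieb inequality \cite{BL} states that
\begin{equation}\label{BL}
\Var F\le\E\la\nabla F,A^{-1}\nabla F\ra .
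\end{equation}
Moreover, constant upper and lower bounds on $W''$ pass to marginals, the bounding matrices being replaced by their Schur complements \cite{BL}. If we condition on some coordinates $x$, whose marginal is $e^{-\bar W}$, and differentiate in a direction $a$ among them, then
\begin{equation}\label{cond}
\begin{gathered}
\partial_a\E[F|x]=\E[\partial_aF|x]-\Cov(F,\partial_aW|x),\\
\partial_a^2\bar W=\E[\partial_a^2W|x]-\Var(\partial_aW|x).
\end{gathered}
\end{equation}

We use Caffarelli's contraction theorem in the following form \cite{Ca,Va,CP}. \emph{If $W_1''\le A\le W_2''$, the Brenier map that transports $e^{-W_1}$ to $e^{-W_2}$ is $1$-Lipschitz.} The next lemma is the argument of \cite{Mi} with a symmetry added.

\begin{lem}\label{milman}
In this situation, let both measures be invariant under a finite abelian group of orthogonal maps. In the sector of any character, the $l$-th min-max value of $\E|\nabla F|^2$ for $e^{-W_1}$ is at most the one for $e^{-W_2}$.
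\end{lem}
\begin{proof}
The Brenier map $\mathcal T$ is unique, so it commutes with the group. Hence $F\mapsto F\circ\mathcal T$ is an isometry from $L^2(e^{-W_2})$ into $L^2(e^{-W_1})$ that preserves the sectors. It does not increase $\E|\nabla F|^2$.
\end{proof}

Suppose $A\le W''\le A'$, and let $X_t$ be the stationary solution of $dX=-\nabla W(X)dt+\sqrt2\,dB$. The Helffer--Sj\"ostrand formula \cite{HS,GOS} reads
\begin{equation}\label{HS}
\Var\la G,X\ra=\int_0^\infty\E\la G,h_t\ra\,dt,\qquad\dot h_t=-W''(X_t)h_t,\quad h_0=G.
\end{equation}

Finally, consider a hard-core polymer gas with activities $z_q$ and sizes $\|q\|$. Suppose that, for every $q$, the sum of $|z_{q'}|e^{(1+s)\|q'\|}$ over the $q'$ incompatible with $q$ is at most $\|q\|$. Then \cite{KP,Ue} the logarithm of the partition function is a sum over clusters. Each term is a constant times the product of the activities in the cluster, and
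\begin{equation}\label{KP}
\sum_{\text{clusters incompatible with }q}|\text{term}|\;e^{s\cdot(\text{total size})}\le\|q\| .
\end{equation}

\section{Spectrum of $H$: Outline of the construction}\label{s3}

The construction consists of four operations.
\begin{enumerate}
\item We split a time step into two halves. The configuration in the middle is continuous. It consists of a real density $Y$ and a point on a compact torus.
\item We show that the law of $Y$ is log-concave, with Hessian close to the Gaussian one, and that the torus carries no low-energy states. Lemma \ref{milman} then compares all the low levels with the Gaussian ones.
\item These estimates are first proven for an approximate ground state, obtained after $T$ time steps. A continuity argument in $\beta$ removes the approximation.
\item For (II), we show that low-lying eigenfunctions depend essentially on finitely many density modes, and that these modes converge to free oscillators.
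\end{enumerate}

\subsection{The half-step configuration}\label{shalf}

Let $\cY$ be the quotient of $\Omega_N\times\R^\cE$ by the relation $(n,\xi)\sim(n+\dv j,\xi-j)$, $j\in\Z^\cE$. The density $Y=n+\dv\xi$ depends only on the class $y=[n,\xi]$.

Fix $n_*\in\Omega_N$. Every $y$ equals $[n_*,\eta]$, where $\eta\in\R^\cE$ is determined modulo the lattice $\mathcal Z$ of divergence-free integer fields. Let $\mathcal Z_\R$ be its real span. Then $\cY$ is the Riemannian product of the affine space of densities $Y$, with the metric given by $(-\Delta)^{-1}$, and the flat torus $\mathcal Z_\R/\mathcal Z$. Accordingly we write $\nabla=\nabla^\parallel+\nabla^\perp$. Translations of $\Lambda$ act isometrically on $\cY$. Define
\[(Bf)(y)=\sum_{(n,\xi)\in y}e^{-|\xi|^2/\beta}e^{-V(n)/2}f(n).\]
The identity
\begin{equation}\label{split}
|\xi|^2+|\xi-j|^2=\tfrac12|j|^2+2|\xi-\tfrac j2|^2
\end{equation}
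shows that $B^*B$ is a multiple of $\T$.

Put $\Psi_T=\T^T\Psi^{Bog}$ and $\Phi=B\Psi_T$. We consider the translation invariant probability measure
\begin{equation}\label{joint}
\text{const}\cdot\Psi_T(n)e^{-V(n)/2}e^{-|\xi|^2/\beta}\,\Phi([n,\xi])\,d\xi\qquad\text{on }\Omega_N\times\R^\cE .
\end{equation}
The laws of $n$ and $y$ are proportional to $\Psi_T\cdot\T\Psi_T$ and to $\Phi^2$. Conditioning $f(n)$ first on $y$ and then on $n$ gives $\T(f\Psi_T)/\T\Psi_T$. This Markov operator is unitarily equivalent to
\begin{equation}
\tilde\T=r^{-1/2}\,\T\,r^{-1/2},\qquad r=\T\Psi_T/\Psi_T .
\end{equation}
We denote its eigenvalues of momentum $P$, in decreasing order, by $1-\kappa_l(P)$. Thus the $\kappa_l(P)$ are the min-max values of $\E\Var(f|y)$ on functions $f(n)$. They are also the min-max values of $\E\Var(F|n)$ on functions $F(y)$, since an operator and its adjoint have the same nonzero singular values. We shall compare them with those of
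\[\cD(F)=\frac\beta2\,\E|\nabla F|^2 .\]

\subsection{Space-time flows}

A history of the system is an integer flow $J$ on a space-time lattice. The currents $j$ live on the edges of copies of $\Lambda$, called layers. The occupation numbers live on the time-like edges between the layers. We use three lattices, each with between $T$ and $2T+1$ layers:
\begin{enumerate}
\item[(a)] a slab with prescribed sources in the first layer and with the other end open;
\item[(b)] a slab with both ends open;
\item[(c)] a lattice that is periodic in time.
\end{enumerate}
At an open end, time-like edges leave the last layer and no conservation law is imposed at their outer endpoints.

Let $\mathcal P$ be the set of plaquettes, including those at an open end, whose outer side is missing. Let $\partial$ be the boundary operator, $\cC=\partial\Z^{\mathcal P}$, and $\cC_\R$ its real span.

In cases (a) and (b), $\cC$ consists of all divergence-free integer flows with zero total flux in the time direction. Indeed, time-like plaquettes push all currents out through an open end. What remains is zero in case (a). In case (b) it is a time independent $n=\dv j$, which is the boundary of columns of plaquettes. This construction also gives a linear choice of $\alpha$ such that
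\begin{equation}\label{push}
x=\partial\alpha,\qquad|\alpha|\le M^C|x|\qquad(x\in\cC_\R).
\end{equation}
In case (c), $\cC$ consists of the divergence-free integer flows with zero flux in all $d+1$ directions.

Let $\sC$ be a covariance on $\cC_\R$ such that, with a constant $C_0=C_0(d,v)$,
\begin{equation}\label{ell}
|J|^2\le C_0\beta\la J,\sC^{-1}J\ra,\qquad\la\partial\alpha,\sC^{-1}\partial\alpha\ra\le C_0|\alpha|^2/\beta .
\end{equation}
Put $s=\beta/2C_0$. Then $\sC'=\sC-s\partial\partial^*\ge\sC/2$. Let $\zeta$ be the centered Gaussian field with covariance $\sC'$. For an integer flow $J_0$ and $x\in J_0+\cC_\R$, define
\[\theta(x)=\sum_{J\in J_0+\cC}e^{-\frac12\la J-x,\sC^{-1}(J-x)\ra}.\]

\begin{prop}\label{theta}
There is a real function $U$ of the edge variables, with
\begin{equation}\label{Ubd}
|\partial_e\partial_{e'}U|\le\delta e^{-\mathrm{dist}(e,e')},\qquad
|\partial_e\partial_{e'}\partial_{e''}U|\le\delta e^{-\mathrm{dist}(e,e')-\mathrm{dist}(e,e'')},
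\end{equation}
such that the following properties hold.
\begin{enumerate}
\item $\theta(x)=\mathrm{const}\cdot(1+O(e^{-cM}))\,\E e^{-U(x+\zeta)}$, where the constant is independent of $J_0$ and $x$. The Hessian of $\log\E e^{-U(x+\zeta)}$, as a function of all edge variables, has norm at most $\delta$.
\item In cases (a) and (b), $\|(\log\theta)''\|\le\delta$.
\item In case (c), and for divergence-free $J_0$, $U$ can be taken invariant under translations and under the spatial point group.
\end{enumerate}
\end{prop}
The proof is given in Section \ref{stheta}.

\section{Rigorous comparison with the Bogoliubov levels}\label{s4}

\subsection{Convexity in the half-step configuration}

Let $\Sigma$ be the multiplier $\hat\Sigma(k)=\frac{\beta\epsilon(k)}4\coth\frac{\omega(k)}2$, $k\neq0$.

\begin{lem}\label{hess}
\begin{enumerate}
\item We have $-\log\Phi=\frac14\la Y-\rho,\Sigma^{-1}(Y-\rho)\ra+R$, where $\|R''\|\le\delta$ in the variable $\eta$.
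\item The law $e^{-W(Y)}dY$ of $Y$ satisfies $(1-\delta)\Sigma^{-1}\le W''\le(1+\delta)\Sigma^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q(J,z)$ be a quadratic polynomial in $J\in J_0+\cC_\R$ and in a parameter $z$, with Hessian $\sC^{-1}$ in $J$. Let $\bar J(z)$ be its minimizer and $Q_0(z)$ its minimum. Then
\begin{equation}\label{QQ}
\sum_{J\in J_0+\cC}e^{-Q(J,z)}=e^{-Q_0(z)}\theta(\bar J(z)).
\end{equation}
The factor $e^{-Q_0}$ is proportional to the integral over real $J$, so it can be computed with $\T^{Bog}$.

1. Up to a constant, $\Phi([n_*,\eta])$ is a sum (\ref{QQ}) on the lattice (a), with $z=\eta$, $n_1=n_*+\dv j_0$, $n_{t+1}=n_t+\dv j_t$ and
\[Q=\frac{|\eta-j_0|^2}\beta+\sum_{t=1}^T\Big[V(n_t)+\frac{|j_t|^2}{2\beta}\Big]+\frac12V(n_{T+1})-\log\Psi^{Bog}(n_{T+1}).\]
The first condition in (\ref{ell}) holds because $\hat v\ge c$. For the second, note that $\partial\alpha$ changes each $n_t$ by the divergence of the values of $\alpha$ on one level of time-like plaquettes, and that $\epsilon\hat u\le C/\beta$.

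Since $\Psi^{Bog}$ is an eigenvector of $\T^{Bog}$, the function $e^{-Q_0}$ is, mode by mode, a convolution of two Gaussians. Their variances are $\beta\epsilon/2$ and $\beta\epsilon/(e^\omega-1)$, and the sum of these is $2\hat\Sigma$. This gives the quadratic term.

For a variation $\dot\eta$, the trial variation $\dot J=0$ gives the value $|\dot\eta|^2/\beta$ to the quadratic part of $Q$. Hence the variation of the minimizer has norm at most $C|\dot\eta|$. Proposition \ref{theta} now bounds $R''$.

2. Expand $\Phi$ in (\ref{joint}) and use (\ref{split}). We get
\begin{equation}\label{Ymid}
Y=\tfrac12(n+n')+\dv\xi' .
\end{equation}
Here $(n,n')$ has law proportional to $\Psi_T(n)\T(n,n')\Psi_T(n')$, and $\xi'$ is an independent white Gaussian field of variance $\beta/4$.

So $e^{-W(Y)}$ is a sum (\ref{QQ}) on the lattice (b), with $z=Y$. The polynomial $Q$ is the action of the flow plus $\frac2\beta\la Y-\bar n,(-\Delta)^{-1}(Y-\bar n)\ra$, where $\bar n=\frac12(n+n')$. Conditions (\ref{ell}) hold as before, and $Q_0''=\Sigma^{-1}$.

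The action of the flow is part of $Q$. Therefore a variation $\dot Y$ changes $\bar J$ by a flow of squared norm at most $C\beta\la\dot Y,\Sigma^{-1}\dot Y\ra$. We conclude by Proposition \ref{theta}.
\end{proof}

\begin{lem}\label{fibre}
For functions $F$ on $\cY$, $\ \Var(F|Y)\le C\,\E[|\nabla^\perp F|^2\,|\,Y]$.
\end{lem}
\begin{proof}
Fix $Y$. By Lemma \ref{hess}, the density on $\mathcal Z_\R/\mathcal Z$ is proportional to $e^{-2R}$. Write a point of this torus as $\partial\lambda+\sum_i\chi_ig_i$. Here $\lambda$ is a field on the plaquettes of $\Lambda$, and $g_i$ equals $L^{1-d}$ on all edges in direction $i$ and zero on the others. Then $\chi\in(\R/\Z)^d$ is well defined, and $|g_i|^2=L^{2-d}\le1$.

First fix $\chi$. The conditional law is the image of a measure $e^{-w(\lambda)}d\lambda$ on a product of circles of length one, with $\|w''\|\le\delta$. Let $\mathcal L$ be its diffusion generator. We use Bochner's formula as in \cite{Le}. On each circle $w$ oscillates by at most $\delta$, and $\partial_iF$ has Lebesgue mean zero. By Wirtinger's inequality,
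\[\E|\mathcal LF|^2\ge\sum_i\E|\partial_i^2F|^2-\delta\,\E|\nabla_\lambda F|^2\ge(4\pi^2e^{-\delta}-\delta)\,\E|\nabla_\lambda F|^2 .\]
Thus the spectral gap of $\mathcal L$ is at least one, and $\Var(F|Y,\chi)\le C\,\E[|\nabla^\perp F|^2|Y,\chi]$.

Apply this bound to $F$ and to $g_i\cdot\nabla R$ in (\ref{cond}). It follows that
\[|\nabla_\chi\E[F|Y,\chi]|^2\le C\,\E[|\nabla^\perp F|^2|Y,\chi],\]
and that the logarithm of the density of $\chi$ has bounded second derivatives. This logarithm is periodic, so it has bounded oscillation. The Poincar\'e inequality on $(\R/\Z)^d$ completes the proof.
\end{proof}

\subsection{The levels of $\tilde\T$}

\begin{prop}\label{compare}
For all $P$ and $l$ we have $\kappa_l(P)\le(1+\delta)\Gamma_l(P)$. If $\kappa_l(P)\le c$, then also
\[\Gamma_l(P)\le(1+\delta+C\kappa_l(P))\,\kappa_l(P).\]
Moreover, for any $f(n)$, the function $\bar F(Y)=\E[f|Y]$ satisfies
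\begin{equation}\label{transfer}
\cD(\bar F)\le(1+\delta)\E\Var(f|y),\qquad\E|f-\bar F|^2\le C\,\E\Var(f|y).
\end{equation}
\end{prop}
\begin{proof}
Let $\gamma_l(P)$ be the min-max values of $\cD$ on functions of $Y$. Suppose first that $Y$ is Gaussian with covariance $\Sigma$. Then $\cD$ is a sum of Ornstein--Uhlenbeck forms with frequencies $\beta\epsilon/2\hat\Sigma=2\tanh(\omega/2)$, and its levels are $\Gamma_l(P)$. Now apply Lemma \ref{milman} twice, in the metric $(-\Delta)^{-1}$, to $e^{-W}$ and to the Gaussians with covariances $\Sigma/(1\mp\delta)$. By Lemma \ref{hess},
\begin{equation}\label{gG}
(1-\delta)\Gamma_l(P)\le\gamma_l(P)\le(1+\delta)\Gamma_l(P).
\end{equation}

\emph{Upper bound.} Given $n$, the field $\xi$ has density proportional to $e^{-|\xi|^2/\beta}\Phi$. By Lemma \ref{hess}, the Hessian of minus its logarithm is at least $2/\beta-\delta$. So (\ref{BL}) gives $\E\Var(F|n)\le(1+\delta)\cD(F)$, and hence $\kappa_l\le(1+\delta)\gamma_l$.

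\emph{Lower bound.} Put $F=\E[f|y]$. Differentiation gives
\[\nabla F=-\frac2\beta\Cov(f,\xi|y),\qquad(\log\Phi)''=-\frac2\beta+\frac4{\beta^2}\Cov(\xi|y).\]
Since $(\log\Phi)''\le\delta$, we have $\Cov(\xi|y)\le(1+\delta)\beta/2$. The Cauchy--Schwarz inequality then yields
\[\cD(F)\le(1+\delta)\E\Var(f|y).\]
Next, $\bar F=\E[F|Y]$, and Lemma \ref{fibre} gives $\E|F-\bar F|^2\le C\cD(F)/\beta$. By (\ref{cond}),
\[\nabla\bar F=\E[\nabla^\parallel F|Y]-2\Cov(F,\nabla^\parallel R|Y).\]
Apply Lemma \ref{fibre} to $F$ and to $a\cdot\nabla^\parallel R$, for a unit vector $a$. The last term then has norm at most $\delta\,\E[|\nabla^\perp F|^2|Y]^{1/2}$. Hence $\cD(\bar F)\le(1+\delta)\cD(F)$, and (\ref{transfer}) follows.

The map $f\mapsto\bar F$ preserves the momentum. On the span of the first $l$ eigenfunctions of momentum $P$, (\ref{transfer}) gives
\[\E|\bar F|^2\ge(1-C\kappa_l)\E|f|^2,\qquad\cD(\bar F)\le(1+\delta)\kappa_l\E|f|^2 .\]
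So $\gamma_l\le(1+\delta)\kappa_l/(1-C\kappa_l)$, and we conclude by (\ref{gG}).
\end{proof}

\subsection{Removal of the cutoff $T$}

Let $E_*$ be the lowest nonzero eigenvalue of $H$.

\begin{lem}\label{cutoff}
If $C_1$ is large enough and $E_*\ge M^{-2}$, then $\|\tilde\T-\T\|\le e^{-M}$.
\end{lem}
\begin{proof}
The constants in this proof do not depend on $C_1$. Before normalization, $\T\Psi^{Bog}(n)$ is a Gaussian sum over $j\in\Z^\cE$ whose covariance lies between $c\beta$ and $C\beta$. It is within a factor $\exp(\pm M^C)$ of the corresponding integral, which is a multiple of $\Psi^{Bog}(n)$. By the Schur test, the normalizing constant of $\T$ is also between $\exp(\pm M^C)$. Since the kernel is positive, we obtain
\[e^{-M^C}\le r\le e^{M^C}\quad\text{on }\Omega_N .\]
The definition of $\T$ also gives, with $b=|n-\rho|^2+|n'-\rho|^2$,
\begin{equation}\label{crude}
e^{-M^C(1+b)}\le\T(n,n')\le e^{M^C-cb/\beta}.
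\end{equation}

Let $\mathcal B=\{|n-\rho|\le M^{C_2}\}$. For $C_2$ large, the parts of $\T$ and $\tilde\T$ with an argument outside $\mathcal B$ have norm at most $e^{-2M}$. In particular, the normalized ground state $\Psi$ has at least half of its mass in $\mathcal B$. This set has at most $e^{M^C}$ points, so $\Psi\ge e^{-M^C}$ at one of them. From $\Psi=\T\Psi$ and (\ref{crude}) we get, for some $C_3$,
\[\Psi\ge e^{-M^{C_3}}\ \text{on }\mathcal B,\qquad\la\Psi,\Psi^{Bog}\ra\ge e^{-M^{C_3}}\|\Psi^{Bog}\| .\]
Both $\Psi_T$ and $\T\Psi_T$ differ from $\la\Psi,\Psi^{Bog}\ra\Psi$ by at most $e^{-TE_*}\|\Psi^{Bog}\|$ in norm. With $C_1=C_3+4$ this gives $|r-1|\le e^{-2M}$ on $\mathcal B$, and the claim follows.
\end{proof}

\begin{thm}\label{main1}
Let $d\ge2$. There are positive constants $\beta_0,L_0,\lambda_0,c,C$, depending only on $d$ and $v$, with the following property. Let $\beta\ge\beta_0$, $L\ge L_0$ and $N\in\Z$. For all $P$ and $l$ such that $\min\{E_l(P),E^{Bog}_l(P)\}\le\lambda_0$,
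\begin{equation}\label{maineq}
|E_l(P)-E^{Bog}_l(P)|\le C\big(e^{-c\beta}+E_l^{Bog}(P)\big)E^{Bog}_l(P).
\end{equation}
\end{thm}
\begin{proof}
Assume first that $E_*\ge M^{-2}$. By Lemma \ref{cutoff} and the min-max principle,
\[|1-e^{-E_l(P)}-\kappa_l(P)|\le e^{-M}.\]
For $(l,P)=(1,0)$, both sides of (\ref{maineq}) vanish. In all other cases $\Gamma_l(P)\ge c/L$, so that $e^{-M}\le\delta\,\Gamma_l(P)$. Proposition \ref{compare} and (\ref{GE}) then give (\ref{maineq}). In particular $E_*\ge c/L\ge2M^{-2}$.

Now fix $L$ and $N$. The gap $E_*$ is continuous in $\beta$, and we have shown that $M^2E_*$ takes no value in $[1,2)$ for $\beta\ge\beta_0$. It remains to see that $M^2E_*\ge1$ for very large $\beta$.

As $\beta\to\infty$, Poisson summation over the divergence-free part of $j$ gives $\T(n,n')=\text{const}\cdot\T^{Bog}(n,n')(1+o(1))$, uniformly in $n,n'$. In the variables $\beta^{-1/2}(n-\rho)$, the kernel $\T^{Bog}$ does not depend on $\beta$, and the mesh of the lattice tends to zero. By convergence of Riemann sums, the traces of all powers of a suitable multiple of $\T$ converge to those of $\T^{Bog}$. Hence the eigenvalues converge, and $E_*\to\min_{k\ne0}\omega(k)>0$.
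\end{proof}

\begin{cor}[Landau's criterion]\label{landau}
Uniformly in $L$ and $N$, we have $E_1(P)\ge c|P|$ for all $P$. For $|P|\le c$,
\[E_1(P)=\sqrt{\hat v(0)}\,|P|\,\big(1+O(e^{-c\beta}+|P|)\big).\]
\end{cor}
\begin{proof}
If $\sum m_kk=P$ modulo $2\pi\Z^d$, then $\sum m_k|k|\ge|P|$. Hence $c|P|\le E_1^{Bog}(P)\le\omega(P)$. If $E_1(P)\le\lambda_0$, the first claim follows from (\ref{maineq}). Otherwise it holds because $|P|$ is bounded. Finally, only momenta $|k|\le C|P|$ contribute to $E_1^{Bog}(P)$, and $\omega(k)=\sqrt{\hat v(0)}|k|(1+O(|k|^2))$.
\end{proof}

\subsection{The limit $L\to\infty$ at fixed coupling}\label{slim}

Fix $\beta\ge\beta_0$. For $p\in\Z^d\setminus\{0\}$ define
\[Z_p(n)=L^{-(d-1)/2}\sum_xe^{-2\pi ip\cdot x/L}n_x .\]
Let $n(t)$ be the stationary Markov chain with transition probabilities $\T(n,n')\Psi(n')/\Psi(n)$.

\begin{prop}\label{clt}
There are numbers $a_s,a_t$, depending on $L$ and $N$, with $|\beta a_s-1|\le\delta$ and $|\beta a_t-\hat v(0)|\le\delta$, such that the following holds. Consider a sequence $L\to\infty$, $N=N(L)$, along which $a_s$ and $a_t$ converge. Take finitely many integer times $t_i$ with $t_i/L\to\tau_i$. Then the variables $Z_p(n(t_i))$ converge jointly in law to centered Gaussian variables, with
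\[\E\,Z_p(\tau)\overline{Z_{p'}(\tau')}=\mathbf 1_{p=p'}\,\frac{\pi|p|}{\sqrt{a_sa_t}}\;e^{-2\pi\sqrt{a_t/a_s}\,|p||\tau-\tau'|}.\]
\end{prop}
The proof is given in Section \ref{sclt}. For $p\in\Z^d$, let $\mu_l(p)$ be the $l$-th smallest of the numbers $\sum_{p'\ne0}m_{p'}|p'|$, where $m_{p'}\in\mathbb N_0$ and $\sum m_{p'}p'=p$.

\begin{thm}\label{main2}
Let $d\ge2$, and let $\beta\ge\beta_0$ be fixed. There are numbers $c_{L,N}=\sqrt{\hat v(0)}\,(1+O(e^{-c\beta}))$ such that, for all $p\in\Z^d$ and $l\ge1$,
\[\lim_{L\to\infty}\ \sup_{N}\ \Big|\frac L{2\pi}E_l\Big(\frac{2\pi p}L\Big)-c_{L,N}\,\mu_l(p)\Big|=0 .\]
\end{thm}
By Corollary \ref{landau}, energies of order $1/L$ occur only for bounded $p$. So the theorem describes all of them.

\begin{proof}
Put $c_{L,N}=\sqrt{a_t/a_s}$. It suffices to treat a sequence as in Proposition \ref{clt}; let $c_\infty$ be the limit of $c_{L,N}$. Since $\|\tilde\T-\T\|\le e^{-M}$ and $E_*\ge c/L$, we may replace $\T$ by $\tilde\T$, both in the statement and in Proposition \ref{clt}.

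The limit process is an Ornstein--Uhlenbeck process. Let $H_\infty$ be minus its generator. The eigenfunctions of $H_\infty$ are Hermite polynomials in the $Z_{p'}$, and its eigenvalues of momentum $p$ are $2\pi c_\infty\mu_l(p)$. For bounded continuous functions $G,G'$ of finitely many modes, Proposition \ref{clt} gives
\begin{equation}\label{conv}
\E\,\overline{G(Z(n(0)))}\,G'(Z(n(t)))\to\la G,e^{-\tau H_\infty}G'\ra\qquad\text{if }t/L\to\tau\ge0.
\end{equation}

\emph{Upper bound.} Take the first $l$ eigenfunctions of $H_\infty$ of momentum $p$, and multiply them by a wide cutoff that depends only on the moduli of the modes involved. As functions of $n$ they have momentum $2\pi p/L$. By (\ref{conv}) with $t=0$ and $t=L$, and by the min-max principle, $\limsup L\kappa_l\le2\pi c_\infty\mu_l(p)$.

\emph{Lower bound.} Let $f$ be a normalized eigenfunction with $\kappa\le K/L$, and let $\varepsilon>0$. We claim that, for large $L$, $f$ is within $\varepsilon$ in $L^2$ of a function $G(Z(n))$. Here $G$ depends on the modes $|p'|\le K'$ only, and $K'$, $\sup|G|$ and the Lipschitz constant of $G$ are bounded in terms of $K$ and $\varepsilon$.

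By (\ref{transfer}), $f$ is within $O(L^{-1/2})$ of $\bar F(Y)$, and $\cD(\bar F)\le2K/L$. Let $\hat F$ be the conditional expectation of $\bar F$ given $Z=(Z_{p'}(Y))_{|p'|\le K'}$. The remaining modes have frequencies at least $cK'/L$. So Lemma \ref{hess} and (\ref{BL}), applied to the conditional law, give
\[\E|\bar F-\hat F|^2\le CK/K'.\]
We fix $K'$ so that this is small.

The law of $Z$ is log-concave, with Hessian bounded above and below by positive constants independent of $L$. The second formula in (\ref{cond}) therefore gives $\Var(\partial_aW|Z)\le\E[\partial_a^2W|Z]\le C$ for unit directions $a$ of the variable $Z$. The first formula then bounds $\E|\nabla_Z\hat F|^2$ uniformly in $L$.

By Caffarelli's theorem, the law of $Z$ is the image of a standard Gaussian under a bi-Lipschitz map with uniform constants. Bounded sets of the Gaussian space $H^1$ are precompact in $L^2$. Hence $\hat F$ is close to a bounded Lipschitz function $G(Z)$, with uniform bounds. Finally, $Z_{p'}(Y)-Z_{p'}(n)\to0$ in probability, by (\ref{Ymid}) and by Proposition \ref{clt} for the times $0$ and $1$. This proves the claim.

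Apply the claim to the first $l$ eigenfunctions of momentum $2\pi p/L$. Along a subsequence, the functions $G_1,\dots,G_l$ converge locally uniformly and $L\kappa_l$ converges to its lower limit $\lambda$. By (\ref{conv}), the limit functions have the following properties, up to errors $O(\varepsilon)$. They are orthonormal. They have momentum $p$, because lattice translations become dense in the torus. On their span, $e^{-H_\infty}\ge e^{-\lambda}$. The min-max principle for $H_\infty$ gives, as $\varepsilon\to0$, $\lambda\ge2\pi c_\infty\mu_l(p)$.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{theta}}\label{stheta}

Write $x-J_0=\partial\alpha$. Poisson summation gives $\theta(x)=\text{const}\cdot\E\,\Theta(x+\zeta)$, where
\begin{equation}\label{Th}
\Theta(x)=\sum_qe^{-2\pi^2s|q|^2}e^{2\pi i\la q,\alpha\ra}.
\end{equation}
The sum runs over the integer plaquette fields $q$ in the range of $\partial^*$; these are the vortices. Each $q$ is closed, that is, its signed sum over the faces of each cube vanishes. Missing edges and faces carry the value zero.

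Call two plaquettes adjacent if they belong to a common cube. Every connected component of $q$ is closed. We call a component \emph{small} if it fits in a cube of side $L/4$.

\emph{Filling.} A small closed $q$ equals $\partial^*m_q$, where $m_q$ is an integer edge field supported in a slightly enlarged bounding box of $q$, with entries at most $C\|q\|_1$. To see this, sum $q$ along the direction $x_1$, starting from the left. This gives $m$ with $\partial^*m=q$.

To the right of the box, $m$ does not depend on $x_1$. There it is a closed field with bounded support in the remaining $d$ variables, so it is the gradient of an integer function $\varphi$. Since $d\ge2$ and the box meets at most one end of the slab, the complement of the box in these variables is connected. So $\varphi$ can be taken to vanish outside the box. It then vanishes at an open end too. Subtracting the gradient of $\varphi\cdot\mathbf 1_{\{x_1\text{ to the right of the box}\}}$ from $m$ gives $m_q$.

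Since $J_0$ and $m_q$ are integer, $e^{2\pi i\la q,\alpha\ra}=e^{2\pi i\la m_q,x\ra}$.

\emph{Small vortices.} Let $e^{-U(x)}$ be the part of (\ref{Th}) in which all components are small. This is a polymer gas with activities $e^{-2\pi^2s|q|^2}e^{2\pi i\la m_q,x\ra}$ and sizes $\|q\|_1$. At most $C^b$ polymers of size $b$ contain a given plaquette. So (\ref{KP}) applies for large $s$, and $U$ is real by the symmetry $q\to-q$.

A cluster of total size $b$ contributes a multiple of $e^{2\pi i\la m,x\ra}$. The support of $m$ has diameter at most $Cb$, and $\|m\|_1\le Cb^{d+2}$. The weight $e^{sb}$ in (\ref{KP}) now gives (\ref{Ubd}).

In case (c), the rule defining $m_q$ commutes with translations. Two local fillings of $q$ differ by a gradient, so they agree on divergence-free fields. Averaging $U$ over the point group thus proves property 3.

\emph{Large vortices.} Group the terms of (\ref{Th}) according to the union $q$ of their large components. Then
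\[e^{U}\Theta=1+\sum_{q\ne0}e^{-2\pi^2s|q|^2}e^{2\pi i\la q,\alpha\ra}e^{-S_q(x)},\]
where $S_q$ is the sum of the cluster terms incompatible with $q$. By (\ref{KP}), $S_q$ and its first two derivatives are bounded by $C\|q\|_1$. A large component has at least $cL$ plaquettes, and there are at most $M^C$ plaquettes in total. The sum is therefore at most
\[\exp\big(M^Ce^{-csL}\big)-1\le e^{-cM}.\]
In cases (a) and (b), (\ref{push}) shows that the same bound holds for its first two derivatives. So in these cases $\|(\log\Theta)''\|\le\delta$.

\emph{The Gaussian average.} Let $\tilde U$ be $U$ or $-\log\Theta$, so that $\|\tilde U''\|\le\delta$. By (\ref{cond}), the second derivative of $-\log\E e^{-\tilde U(x+\zeta)}$ in a direction $a$ is $\E\partial_a^2\tilde U-\Var(\partial_a\tilde U)$, computed with the weight $e^{-\tilde U}$. By (\ref{ell}) and (\ref{BL}), the variance is at most $2C_0\beta\delta^2|a|^2$. This proves properties 1 and 2. \qed

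\subsection{Proof of Proposition \ref{clt}}\label{sclt}

\emph{Step 1. Reduction to a convex model.} By (\ref{crude}), $\Tr\T\le e^{M^C}$. Since $E_*\ge c/L$, we get $\Tr\T^{\lfloor T/2\rfloor}\to1$. So we may compute with histories of period $T$, that is, on the lattice (c). Their weight is
\[e^{-\frac12\la J-\bar X,A(J-\bar X)\ra}.\]
Here $\beta A$ is the identity on currents and convolution with $v$ on occupation numbers. The flow $\bar X$ equals $\rho$ on time-like edges and zero on the others.

The histories with given spatial fluxes form a coset of $\cC$ inside $\bar X+w+\cC_\R$, where $w$ is a constant spatial field. By Proposition \ref{theta}, the weight of this coset is proportional to
\[(1+o(1))\,e^{-\frac12\la w,Aw\ra}\,\E e^{-U(\bar X+w+\zeta)}.\]
The logarithm of the last factor is even in $w$ and has Hessian at most $\delta$. So the norm $|w|$ is tight, and we may condition on a value of $w$ with $|w|$ bounded.

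Let $\Pi$ be the orthogonal projection onto $\cC_\R$. It is a Fourier multiplier that is smooth away from the origin and annihilates constants. We have $\sC=(\Pi A\Pi)^{-1}$ and $\sC'=(\Pi A'\Pi)^{-1}$, where
\[A'=A+sA\partial\partial^*A+s^2A\partial\partial^*A\partial\partial^*A+\dots\]
has an exponentially decaying kernel. Let $X\in\cC_\R$ have density proportional to $\exp(-\frac12\la X,A'X\ra-U(\bar X+w+X))$.

A real linear combination of the $Z_p(n(t_i))$ has the form $\la F,J\ra$. Here $|\partial^*F|^2=O(1/L)$ and $|\Pi F|=O(1)$. The part of $\Pi F$ with frequencies above $K/L$ has squared norm $O(1/K)$. Put $G=(\sC')^{-1}\sC\Pi F$, so that $|G-\Pi F|\to0$. Completing the square and using Proposition \ref{theta}, we obtain
\[\log\E e^{\la F,J\ra}=\log\E e^{\la G,X\ra}+o(1)=\int_0^1(1-b)\Var_{b}\la G,X\ra\,db+o(1).\]
Here $\Var_b$ refers to the law of $X$ tilted by $e^{b\la G,X\ra}$. The linear term vanishes by translation invariance.

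Call a sequence of deterministic fields \emph{slow} if their norms are bounded and their frequencies are at most $K/L$, for a fixed $K$. A slow field satisfies $\|H\|_\infty\to0$ and $|\nabla H|\to0$. By (\ref{BL}), we can approximate $G$ by a slow field inside the variance. So it suffices to find a constant matrix $\mathbf a=\mathrm{diag}(a_s,\dots,a_s,a_t)$ such that, for slow $H=\Pi H$,
\begin{equation}\label{goal}
\Var_b\la H,X\ra=\la H,(\Pi\mathbf a\Pi)^{-1}H\ra+o(1).
\end{equation}
Indeed, at small spatial frequency $k$ and time frequency $\nu$, the time-time entry of $(\Pi\mathbf a\Pi)^{-1}$ is asymptotic to $k^2/(a_tk^2+a_s\nu^2)$. Its Fourier transform in $\nu$ gives the stated covariance.

\emph{Step 2. Products of slow and stationary fields.} In Steps 2 and 3, let $w=0$ and $b=0$. Let $X_\sigma$ be the stationary Langevin process of $X$, with auxiliary time $\sigma$, and put $a(\sigma)=A'+U''(\bar X+X_\sigma)$. We regard edge fields as $\R^{d+1}$-valued fields on the sites. We write $\|\cdot\|$ for the norm in $L^2(\text{probability};\ell^2)$.

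Consider sequences, indexed by $L$, of translation covariant random fields $\psi$. Call $\psi$ \emph{elementary} if $\psi(0)$ is a function of $X_{\sigma_1},\dots,X_{\sigma_m}$, for fixed times, such that its supremum and the sum of the suprema of all its partial derivatives are bounded uniformly in $L$. Call $\psi$ \emph{good} if, asymptotically in $L$, $\psi(0)$ can be approximated in $L^2$ to any accuracy by elementary fields.

The joint law of the $X_{\sigma_i}$ satisfies a uniform Poincar\'e inequality. This follows from (\ref{BL}) and from the Lipschitz dependence of the process on its initial value and on the Brownian path. For elementary $\psi$, Young's inequality then gives
\[\Var\Big(\sum_xg(x)\psi(x)\Big)\le C|g|^2\qquad\text{for all }g.\]
So the spectral density of $\psi-\E\psi$ is bounded. Let $\Pi_\varepsilon$ be $\Pi$ with the frequencies below $\varepsilon$ smoothly cut off. For a slow scalar field $H$ we get
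\[\|(\Pi-\Pi_\varepsilon)(H(\psi-\E\psi))\|^2+\|H(\Pi-\Pi_\varepsilon)\psi\|^2\le C(\varepsilon+1/L)^d .\]
The same bound holds for $\E|(\Pi-\Pi_\varepsilon)\psi(0)|^2$.

The kernel of $\Pi_\varepsilon$ decays rapidly, uniformly in $L$. Hence $\Pi_\varepsilon\psi$ is elementary, and the commutator of $\Pi_\varepsilon$ with $H$, applied to $\psi$, has norm $O(|\nabla H|)$. By (\ref{Ubd}), both statements also hold for $a(\sigma)$. We conclude that $\Pi$ and $a(\sigma)$ preserve good fields, and that for good $\psi$ and slow $H$
\begin{equation}\label{two}
\|\Pi(H\psi)-\Pi(H\E\psi)-H\Pi\psi\|\to0,\qquad\|a(\sigma)(H\psi)-Ha(\sigma)\psi\|\to0 .
\end{equation}
By dominated convergence, (\ref{two}) extends to integrals over the auxiliary times and to convergent series of good fields.

\emph{Step 3. The effective matrix.} For $\sigma\ge\sigma'$, define a matrix valued stationary field $\phi(\sigma,\sigma')$ by
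\[\partial_\sigma\phi=-\Pi a(\sigma)\phi,\qquad\phi(\sigma',\sigma')=-\Pi a(\sigma')\mathbf 1 ,\]
where the columns of $\mathbf 1$ are the constant unit fields. The field $\phi$ has mean zero. By its time-ordered expansion, (\ref{two}) applies to $\phi$ and to $a\phi$. Put
\[\bar a=\E\,a\mathbf 1,\qquad\mathcal K(\sigma-\sigma')=\E\,a(\sigma)\phi(\sigma,\sigma'),\qquad\mathbf a=\bar a+\int_0^\infty\mathcal K .\]
Since $\Pi A'\mathbf 1=0$ and $\Pi a\Pi\ge c\Pi/\beta$, we have $\|\mathcal K(\sigma)\|\le\delta e^{-c\sigma/\beta}$. So $\beta\mathbf a$ is within $\delta$ of $\mathrm{diag}(1,\dots,1,\hat v(0))$. The matrix $\mathbf a$ commutes with the point group, so it has the required diagonal form.

Let $m_\sigma$ solve
\[\dot m_\sigma=-\Pi\Big(\bar a\,m_\sigma+\int_0^\sigma\mathcal K(\sigma-\sigma')m_{\sigma'}d\sigma'\Big),\qquad m_0=H.\]
This solution is slow, and it decays exponentially because $\mathcal K$ is small. Integrating the equation gives $\int_0^\infty m_\sigma d\sigma=(\Pi\mathbf a\Pi)^{-1}H$. Using pointwise products, set
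\[\tilde h_\sigma=m_\sigma+\int_0^\sigma\phi(\sigma,\sigma')m_{\sigma'}\,d\sigma' .\]
By (\ref{two}), $\|\partial_\sigma\tilde h+\Pi a(\sigma)\tilde h\|\to0$. Let $h$ be the solution of $\dot h=-\Pi a h$ with $h_0=H$, as in (\ref{HS}). Gronwall's inequality gives $\|h_\sigma-\tilde h_\sigma\|\to0$ for each $\sigma$. Since $\E\tilde h_\sigma=m_\sigma$, and $h_\sigma$ decays exponentially, uniformly in $L$, formula (\ref{HS}) proves (\ref{goal}) for $w=0$ and $b=0$.

\emph{Step 4. General $w$ and $b$.} Let $X'_\sigma$ be the stationary process with parameters $w$ and $b$, driven by the same Brownian motion. Let $a'(\sigma)$ and $h'_\sigma$ be the corresponding Hessian and solution. By uniform convexity,
\[|X'_\sigma-X_\sigma|\le C(|w|+|G|)\le C .\]
The third derivative bound in (\ref{Ubd}) therefore gives $|(a'-a)g|\le C\|g\|_\infty$ for every field $g$.

By Step 3, $h_\sigma$ is approximated in the norm $\|\cdot\|$ by sums and integrals of products of a slow field and a bounded field. The supremum of such a product tends to zero. As $a'-a$ is also bounded on $\ell^2$, we obtain $\|(a'-a)h_\sigma\|\to0$. Gronwall's inequality yields $\|h'_\sigma-h_\sigma\|\to0$, and (\ref{HS}) gives (\ref{goal}) in general. \qed

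\end{document}
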